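\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\s{\mathfrak{s}}
\def\t{\mathfrak{t}}
\def\gr{\operatorname{gr}}
\def\lk{\operatorname{lk}}
\def\Spinc{\operatorname{Spin}^c}
\def\varep{\varepsilon}

\title{A realization theorem for knot Floer complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite bifiltered complexes over $\Q$ are locally equivalent to the knot Floer complex of a knot in $S^3$: the only restriction is conjugation symmetry. Over $\F_2$ we prove the same for the chain complexes of bifiltered CW complexes of any dimension. The proof moves a local equivalence class from a single spin$^c$ structure on a rational homology sphere into $S^3$.
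\end{abstract}

\maketitle

\section{Introduction}

The concordance invariants $\tau$, $\varep$, $\Upsilon$, $V_i$ and $\varphi_j$ are all functions of one object, the local (or stable) equivalence class of the knot Floer complex \cite{OSknots, R, Homsurvey, Zsum, DHST}. To compare such invariants one needs knots with prescribed complexes, and these have been found one family at a time. The following is a typical case.

\begin{Theorem}[{\cite[Theorem 2]{Homnote}}]
Some knots in $S^3$ have vanishing $\Upsilon$ and non-vanishing $\varep$.
\end{Theorem}

\noindent Hom's proof uses a sum of iterated torus knots from whose complex a chosen staircase splits off. In the opposite direction, Ozsv\'ath-Stipsicz-Szab\'o \cite[Proposition 9.4]{OSS} wrote down a complex with $\varep=0$ and $\Upsilon\not\equiv0$. Hanselman-Kutluhan-Lidman \cite{HKL} showed that it is not itself the complex of a knot, which does not decide whether its local equivalence class is realized. Behind such examples is the geography problem, raised for $\varep$-equivalence by Hedden-Watson \cite[Section 6]{HW} and studied algebraically by Popovi\'c \cite{Pop1}: which classes come from knots in $S^3$?

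Let $\F$ be $\Q$ or $\F_2$, and let $R=\F[U,V]$. A complex over $R$ is \emph{knot-like} if setting $V=1$ or $U=1$ gives the Floer complex of $S^3$, up to graded homotopy equivalence. Its \emph{conjugate} $\overline C$ is obtained by exchanging $U$ and $V$. We call $C$ \emph{finite} if, in the language of $CFK^\infty$, it is $G\otimes\F[U,U^{-1}]$ for a finite-dimensional graded $\Z^2$-filtered complex $G$. No knot is known whose complex is not finite \cite{Han}, although there are abstract complexes that are not \cite{Pop2}. We call $C$ \emph{cellular} if $G$ can be taken to be the shifted reduced chain complex of a bifiltered finite CW complex. We prove the following.

\begin{Theorem}\label{thm:main}
Let $C$ be a knot-like complex which is either finite over $\Q$ or cellular over $\F_2$. Then $C$ is locally equivalent to the knot Floer complex of a knot in $S^3$ if and only if $C$ is locally equivalent to $\overline C$.
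\end{Theorem}

\noindent There is no restriction on the dimension of the cells, or on the horizontal, vertical and diagonal arrows. In particular $C\otimes\overline C$ is realized for every such $C$. The same method gives a statement with no finiteness hypothesis.

\begin{Theorem}\label{thm:QHS}
Let $J$ be a null-homologous knot in a rational homology sphere $Y$, and let $\t$ be a spin$^c$ structure with $\widehat{HF}(Y,\t)\cong\F$. Suppose that the knot Floer complex of $(Y,J,\t)$ is locally equivalent to its conjugate, as it is when $\t$ is self-conjugate. Then, up to a grading shift, it is locally equivalent to the complex of a knot in $S^3$.
\end{Theorem}

Theorem \ref{thm:main} turns questions about the existence of knots into linear algebra. We illustrate this with the two questions raised in the introduction of \cite{Homnote}.

\begin{Corollary}\label{cor:eps}
There is a knot with $\varep=0$ and $\Upsilon\not\equiv0$. There is also a knot with $\varep=0$ and $\Upsilon\equiv0$ whose complex has infinite order in the local equivalence group.
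\end{Corollary}

The proof has three parts. First we realize $C$ in one spin$^c$ structure on a rational homology sphere, by repeated large surgery. Next we show that a knot can be pushed through a negative definite cobordism so that its new complex is, above any given $\delta$-grading, a sum of copies of the old one, indexed by the spin$^c$ structures on the cobordism. Finally we isolate one conjugate pair of these copies by passing through a lens space.

The Floer-theoretic inputs are the surgery formulas of \cite{OSknots, OSinteger, OSrational, Zsurgery}. Filtered cubical complexes are familiar from lattice cohomology \cite{Nem}, and the stability of the $\delta$-grading under twisting from \cite{LC}. The closest realization result that we know is due to Cheng-Li-Wang \cite{CLW}, who exhibit simplicial chain complexes as summands of the fully blocked grid complex of a knot. Their theorem concerns $\widehat{HFK}$, and does not prescribe the local equivalence class.

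\section{The complexes}

Our complexes are free $R$-modules with a bigrading $(\gr_w,\gr_z)$, in which $U$, $V$ and $\partial$ have bidegrees $(-2,0)$, $(0,-2)$ and $(-1,-1)$. Put $\delta=(\gr_w+\gr_z)/2$. We allow infinite rank, provided only finitely many basis elements lie above any given value of $\delta$. Knot-like complexes have finite rank. We write $U^aV^bC$ for $C$ with its bigrading lowered by $(2a,2b)$.

A \emph{local map} is a chain map of bidegree zero that is non-zero on homology after inverting $UV$. For knot-like complexes we write $C\le D$ if there is a local map $C\to D$, and $C\sim D$ if $C\le D\le C$. The classes form a group under tensor product, with inverse the dual $C^*$. The classes of knots in $S^3$ form a subgroup, whose elements we call \emph{realized}.

A complex $P$ is \emph{$r$-small} if the homology of $P/(U,V)$ vanishes for $\delta>-r$. By cancellation, $P$ is then homotopy equivalent to a complex whose basis lies in $\delta\le-r$.

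\begin{lemma}\label{lem:lift}
For each knot-like $C$ there is an $r$ with the following property. Let $D$ be knot-like, and let $F\colon\bigoplus_iE_i\to D$ be a chain map of bidegree zero with $r$-small cone. Suppose that each $E_i$ either is $r$-small, or has the form $U^aV^bE$ with $E$ knot-like and admits a local map to $C$. Then $D\le C$.
\end{lemma}

\begin{proof}
Let $\Gamma X$ be the fiber of $X[U^{-1}]\oplus X[V^{-1}]\to X[(UV)^{-1}]$. If $X$ is knot-like, the three localizations have the same homology as those of $R$. So the part of $H_*(\Gamma X)$ in even bidegrees is a copy of $R$, and it injects into $H_*(X[(UV)^{-1}])$. Taking $X=D^*\otimes C$ gives a local map $\sigma\colon D\to\Gamma C$. Taking $X=E^*\otimes C$ shows that the homotopy classes of bidegree zero maps $U^aV^bE\to\Gamma C$ form a space of dimension at most one.

Let $I=R[(UV)^{-1}]/(R[U^{-1}]+R[V^{-1}])$, which is spanned by the $U^{-a}V^{-b}$ with $a,b\ge1$. The exact sequence
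\[0\to C\to C[U^{-1}]\oplus C[V^{-1}]\to C[(UV)^{-1}]\to C\otimes I\to0\]
shows that a map from a free complex $P$ to $\Gamma C$ lifts to $C$ exactly when a natural obstruction in $H_*\operatorname{Hom}(P,C\otimes I)$ vanishes. The obstruction has $\delta$-degree one. Since $C\otimes I$ is bounded below in $\delta$, we can choose $r$ so that this homology vanishes in degrees $|\delta|\le2$ whenever $P$ is $r$-small.

The obstruction for $\sigma$ is then detected by its restrictions to the $E_i$. It vanishes on the $r$-small ones. On any other $E_i$, the map $\sigma F$ is homotopic to a multiple of $E_i\to C\to\Gamma C$, so it vanishes there too. Thus $\sigma$ lifts to a local map $D\to C$.
\end{proof}

A finite complex is given by a graded complex $G$ with a finite basis, in which each basis element $x$ has a \emph{position} $(i(x),j(x))\in\Z^2$ and $\partial$ increases neither coordinate. Over $R$, an element of degree $d$ has bigrading $(d-2i,d-2j)$, and an arrow $x\to y$ is weighted by $U^{i(x)-i(y)}V^{j(x)-j(y)}$. In the knot-like case we normalize $H_*(G)$ to lie in degree zero. Then $G\{i\le a\}$ and $G\{j\le a\}$ are acyclic for $a<0$, and include quasi-isomorphically into $G$ for $a\ge0$. The complex is cellular if the basis consists of the cells, other than the base point, of a finite based CW complex in which the cells with position $\le(a,b)$ form a subcomplex for every $(a,b)$. An overall shift of degree is allowed.

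\begin{lemma}\label{lem:cellular}
Every finite complex over $\Q$ is cellular. Over $\F_2$, so is the reduction of any finite complex over $\Z$ that is concentrated in three consecutive degrees.
\end{lemma}

\begin{proof}
Shift the degrees into $[k,2k-2]$ for some large $k$, the lowest being $k$, and attach cells in order of dimension. If $x$ has degree $d$, then $\partial x$ is a top-dimensional cycle in the part of the $(d-1)$-skeleton lying below the position of $x$. This subcomplex is $(k-1)$-connected. By the rational Hurewicz theorem a non-zero multiple of $\partial x$ is spherical, so we may attach a cell and rescale $x$. In the second case no rescaling is needed, since the Hurewicz map is onto in degrees $k$ and $k+1$.
\end{proof}

Call a finite complex \emph{positive} if all of its positions are $\ge(0,0)$. The next lemma is a variant of the splitting of staircases in \cite[Lemma 3.1]{HHN}.

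\begin{lemma}\label{lem:positive}
If $C$ is cellular and knot-like, then there are positive cellular knot-like complexes $S$ and $C'$ with $S\cong\overline S$ and $C'\sim C\otimes S$.
\end{lemma}

\begin{proof}
Let $S_N$ be the staircase with vertices at $(0,N)$, $(1,1)$, $(N,0)$ and edges at $(1,N)$, $(N,1)$. Let $K_f$ denote the complex $R\xrightarrow{f}R$. Then $C\otimes S_N$ is obtained from a copy of $C$, translated by $(1,1)$, by attaching $C\otimes K_U$ and $C\otimes K_V$. The attaching maps are $V^{N-1}$ and $U^{N-1}$ times chain maps.

Now $C\otimes K_U$ is a free resolution of $C/UC$, which is a complex over $\F[V]$ with one free summand in its homology, lying in the column $i=0$. So $C\otimes K_U$ is homotopy equivalent to the sum of one copy of $K_U$, in the columns $i=0,1$, and some copies of $K_U\otimes K_{V^k}$. For large $N$, multiplication by $V^{N-1}$ is null-homotopic on the latter, so they split off from $C\otimes S_N$. The same applies to $C\otimes K_V$. If the coordinates of $C$ are $\ge-g$, with $g>0$, then for large $N$ those of the remaining summand are $\ge-g+1$.

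Repeating this, we find a tensor product $S$ of staircases with $C\otimes S\simeq C_0\oplus T$ as finite complexes. Here $C_0$ is positive, and all $T\{i\le a\}$ and $T\{j\le a\}$ are acyclic. Let $X^+$ be obtained from $X$ by replacing each position $(i,j)$ by $(\max(i,0),\max(j,0))$. This operation preserves cellularity, direct sums, filtered homotopy equivalences and the stated property of $T$. Hence $C'=(C\otimes S)^+\simeq C_0\oplus T^+$ is as required.
\end{proof}

Let $\mathbf I$ be the poset $0<*>1$, with chain complex $\partial(*)=[1]-[0]$. Let $\mathbf I^{op}$ be the opposite poset, with the dual complex. For $\Pi=\mathbf I^n\times(\mathbf I^{op})^m$, the tensor product $G_\Pi$ has basis $\Pi$ and one-dimensional homology. Two order-preserving functions $h_1,h_2\colon\Pi\to\Z$ assign positions to this basis, and so define a finite complex $G_\Pi(h_1,h_2)$.

\begin{lemma}\label{lem:cube}
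Every positive cellular knot-like complex is homotopy equivalent to some $G_\Pi(h_1,h_2)$ with $h_1,h_2\ge0$.
\end{lemma}

\begin{proof}
Let $Z$ be the CW complex. It has the $\F$-homology of a sphere, so it is stably a sphere after localizing rationally or at $2$. After suspending, we therefore have a map $Z\to S^{m-1}$ inducing an isomorphism on $\F$-homology. Its mapping cone $Z'$ is $\F$-acyclic and contains $O=S^{m-1}$. The filtered complex $C_*(Z',O)$ is a shift of the given one. By simplicial approximation, one cell at a time, we may assume that $Z'$ is a simplicial complex with $n$ vertices, that each simplex outside $O$ has a position, and that $O$ is the boundary of the $m$-dimensional cross-polytope.

For simplices $\emptyset\ne\sigma\subset\tau$ of $Z'$, let $[\sigma,\tau]\in\mathbf I^n$ have coordinates $1$ on $\sigma$, $*$ on $\tau\setminus\sigma$, and $0$ elsewhere. These cubes form the standard cubical subdivision of $Z'$ \cite{BP}. Identify $(\mathbf I^{op})^m$ with the set of faces $y$ of $O$, including the empty one. Consider the downward closed sets
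\[\Pi_0=\{([\sigma,\tau],y):\tau\in O,\ y\subset\sigma\},\qquad
\Pi_1=\Pi_0\cup\{([\sigma,\tau],\emptyset):\tau\in Z'\}.\]

The complex spanned by $\Pi_0$ is acyclic: filtering by the first factor leaves the augmented chain complexes of the non-empty simplices $\sigma$. The inclusion of $\Pi_1$ in $\Pi$ is a quasi-isomorphism, as one sees by filtering by $y$. Indeed, for $y=\emptyset$ we get the inclusion of the acyclic complex $Z'$ in the cube. For $y\ne\emptyset$ we get the inclusion of the union of the cubes $[y,\tau]$, $\tau\in O$, which is star-shaped about $[y,y]$.

Give $\Pi_0$ the position $(0,0)$, give $([\sigma,\tau],\emptyset)\in\Pi_1\setminus\Pi_0$ the position of $\tau$, and give $\Pi\setminus\Pi_1$ the position $(M,M)$ with $M$ large. This assignment is order-preserving. The first and last pieces are acyclic and each sits at a single position, so they are contractible over $R$. What remains is $C_*(Z',O)$.
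\end{proof}

\section{The Heegaard diagrams}

From now on, all closed three-manifolds are rational homology spheres unless we say otherwise. Knot Floer complexes and triangle maps are defined over $\Z$ \cite{OSknots, OStriangles, AM}, and we tensor them with $\F$.

For a knot $J\subset Y$, let $[J]\in H^2(Y)$ be the difference $\s_w(\mathbf x)-\s_z(\mathbf x)$, which is Poincar\'e dual to $\pm J$. Let $C(Y,J,\t)$ be the knot Floer complex spanned by the generators with $\s_w=\t$. We normalize its gradings by subtracting $d(Y,\t)$ and $d(Y,\t-[J])$. Call $\t$ \emph{simple} if $\widehat{HF}(Y,\t)\cong\F$. The complex is knot-like when $\t$ and $\t-[J]$ are simple. It is unchanged by connected sum with a manifold in a simple spin$^c$ structure, it is dualized by mirroring, and
\begin{equation}\label{eq:conj}
C\big(Y,J,\overline{\t-[J]}\big)\simeq\overline{C(Y,J,\t)}.
\end{equation}

A \emph{definite cobordism} $W\colon Y\to Y'$ is a negative definite cobordism with $b_1=0$. Each $\s\in\Spinc(W)$ induces an isomorphism on $HF^\infty$ \cite[Section 9]{OSabs}, so
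\[\kappa(\s)=\frac12\Big(d(Y',\s)-d(Y,\s)-\frac{c_1(\s)^2+b_2(W)}4\Big)\]
is a non-negative integer. We call $\s$ \emph{sharp} if $\kappa(\s)=0$. The function $\kappa$ is additive under composition and sum, and takes each value only finitely often. A blow-up on whose exceptional class $c_1$ has the value $x$ contributes $(x^2-1)/8\ge(|x|-1)/4$.

A \emph{marked diagram} is a Heegaard diagram with a finite set of marked points and a chosen spin$^c$ class of generators. Use one marked point $o$ to define $CF^\infty$, over $\F[u,u^{-1}]$. For a marked point $p$, choose an integer function $h_p$ on the generators with
\[h_p(\mathbf x)-h_p(\mathbf y)=n_p(\phi)-n_o(\phi)\qquad\text{for }\phi\in\pi_2(\mathbf x,\mathbf y).\]
The $u^a\mathbf x$ with $a\ge h_p(\mathbf x)$ span a subcomplex, which is a copy of $CF^-$ with basepoint $p$. We call it a \emph{lattice at $p$}; it is unique up to multiplication by powers of $u$. Two marked points determine a knot, and lattices at those points determine its knot Floer complex.

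\begin{lemma}\label{lem:large}
Let $L$ and $L'$ be lattices at points $p$ and $q$ of a marked diagram for $Y$. Let $Y^+$ be a sufficiently large positive surgery on the knot determined by $p$ and $q$. Then $Y^+$ has a marked diagram with one more point $r$, and there is a homotopy equivalence $CF^\infty(Y^+)\to CF^\infty(Y)$ with the following properties.
\begin{enumerate}
\item It identifies the lattices at each old point, and identifies a lattice at $r$ with $L\cap L'$. Its inverse and the homotopies respect these subcomplexes.
\item The resulting maps between lattices at an old point, and from the lattice at $r$ to $L$, are induced by spin$^c$ structures on the definite $2$-handle cobordism $Y^+\to Y$.
\end{enumerate}
For sufficiently negative surgery, \textup{(1)} holds with $L+L'$ in place of $L\cap L'$.
\end{lemma}

\begin{proof}
This is the large surgery theorem \cite[Theorem 4.1]{OSknots}, \cite[Theorem 4.1]{OSrational}. We recall its proof in order to follow the extra points.

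By Heegaard moves that avoid the marked points, add a tube with feet next to $p$ and $q$, whose belt circle $\mu$ is a $\beta$-curve and which one $\alpha$-curve crosses once. Form $\boldsymbol\gamma$ from $\boldsymbol\beta$ by replacing $\mu$ with a longitude wound $N$ times around the tube. Place $r$ and $r'$ on the $p$-side and the $q$-side of $\mu$, in the same region of the $(\alpha,\gamma)$-diagram. Each old generator $\mathbf x$ gives generators $\mathbf x_i$, where $i$ records the place in the winding region relative to $\mu$. A small triangle joins $\mathbf x_i$ to $\mathbf x$. It misses the old marked points and has $(n_r,n_{r'})=(\max(i,0),\max(-i,0))$.

The $\mathbf x_i$ with $i=h_q(\mathbf x)-h_p(\mathbf x)$ lie in one spin$^c$ class. Any other generator of the winding region in this class would be at distance at least $N-O(1)$ from them. Moving $\mu$ through the middle third of the winding region gives about $N/3$ distinct classes, while the number of generators outside that region is independent of $N$. So we may assume that our class contains no other generators.

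The triangle map in the spin$^c$ structure of the small triangles sends $\mathbf x_i$ to $\pm\mathbf x$, plus terms of larger area. By positivity of multiplicities it respects the lattices at the old points, and it sends a lattice at $r$ into both $L$ and $L'$. Its leading term is a bijection of each old lattice, and takes the lattice at $r$ onto the span of the $u^a\mathbf x$ with $a\ge\max(h_p,h_q)(\mathbf x)$. By the area filtration the map itself has these properties. Reversing orientation dualizes the complexes and exchanges intersections with sums, which gives the last statement.
\end{proof}

\begin{lemma}\label{lem:diagram}
Suppose that $h_1,h_2\ge0$ and that $C=G_\Pi(h_1,h_2)$ is knot-like. Then $C\simeq C(Y,J,\t)$ for some $Y$, $J$ and $\t$. Moreover, there are a definite $2$-handle cobordism $X\colon Y\to Y_0$ and a simple $\t_0\in\Spinc(Y_0)$ such that each of $\t$ and $\t-[J]$ extends to a sharp spin$^c$ structure on $X$ restricting to $\t_0$.
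\end{lemma}

\begin{proof}
Choose $M$ larger than $n+m+1$ and all values of $h_1$ and $h_2$. In $\mathbb R^2/\Z^2$, let $\alpha$ be horizontal. Let $\beta$ be the graph of a function $\varphi$ with $\varphi(x+1)=\varphi(x)+N$, where $N$ is large. Arrange that $\varphi$ has exactly three zeros, all in $(0,1)$, with a peak of height greater than $M$ and a valley of depth greater than $M$ between them. This is a diagram for a lens space, and the three zeros form one spin$^c$ class.

There are two bigons. They both leave the middle zero or both enter it, and replacing $\varphi$ by $-\varphi$ exchanges these cases. So we obtain the complex of $\mathbf I$ or of $\mathbf I^{op}$, as we please. Put $o$ on the line $x=0$, and mark a point of multiplicity $M$ in each bigon. The functions $h_p$ at these two points are $M$ times the indicator functions of $\{\pi\ge0\}$ and $\{\pi\ge1\}$.

Take the connected sum at $o$ of one such diagram for each factor of $\Pi$. A class between generators is $k$ times the surface plus a signed sum of bigons, with at most one negative bigon in each factor. Its index is $2k$ plus the signed number of bigons. If its multiplicities are non-negative, then $k\ge0$, and $k\ge M$ when a negative bigon occurs. Hence the only non-negative classes of index one are single bigons. After changing signs of generators, the complex is $G_\Pi\otimes\F[u,u^{-1}]$.

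Lemma \ref{lem:large} lets us add a point whose function is the maximum or minimum of two that we already have, and the lattices at $o$ supply the constants. Minima give $M\cdot\mathbf 1_{\ge\pi}$ for every $\pi\in\Pi$. For $h=h_1$ or $h_2$ we have
\[h=\max_{\pi\in\Pi}\ \min\big(h(\pi),\,M\cdot\mathbf 1_{\ge\pi}\big).\]
So finitely many surgeries give a marked diagram for a manifold $Y_0$ with lattices $L_0$, $L_1$, $L_2$ corresponding to $0$, $h_1$, $h_2$. The spin$^c$ structure $\t_0$ at $o$ is simple, since $L_0\simeq G_\Pi\otimes\F[u]$.

Apply Lemma \ref{lem:large} twice more, to create points $w$ and $z$ with lattices $L_0\cap L_1=L_1$ and $L_0\cap L_2=L_2$. They determine a knot $J\subset Y$ with complex $C$. Let $X$ be the union of these last two cobordisms. By part (2) of that lemma, the inclusions of $L_1$ and $L_2$ in $L_0$ are induced by spin$^c$ structures on $X$. The inclusions are quasi-isomorphisms because $C$ is knot-like, so those spin$^c$ structures are sharp.
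\end{proof}

\section{The transfer}

Let $J\cup e$ be a link in $Y$, with basepoints $w,z$ on $J$ and $w',z'$ on $e$. Its Floer complex has four absolute Maslov gradings, one for each choice of a basepoint type on each component. Let $\bar\delta$ be their average. They satisfy
\begin{equation}\label{eq:lk}
\gr_{w,w'}+\gr_{z,z'}-\gr_{w,z'}-\gr_{z,w'}=-2\lk(J,e),
\end{equation}
where $\lk$ is the rational linking number. In $S^3$ this is the usual rule for reversing a component. It passes to $Y$ through a surgery presentation, since the corresponding alternating sum of the terms $c_1^2/4$ is twice the intersection number of the two annuli.

\begin{lemma}\label{lem:twist}
There are knots $J_n\subset Y\setminus e$, isotopic to $J$ in $Y$ and homologous to $J$ in $Y\setminus e$, such that $\widehat{HFL}(Y,J_n\cup e)$ is supported in $\bar\delta\le c-n$ for a constant $c$.
\end{lemma}

\begin{proof}
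Choose an admissible diagram in which $e$ has two pairs of basepoints $w_k',z_k'$, and each pair lies in a disk bounded by a $\beta$-curve $\beta_k$. Both $\beta_k$ then border the component of the complement of $\boldsymbol\beta$ that contains $w$ and $z$. Join $z$ to $z_1'$, and $w$ to $z_2'$, by disjoint arcs that cross $\boldsymbol\beta$ only once, on $\beta_1$ and $\beta_2$ respectively. Let $D_1$ and $D_2$ be thin disk neighborhoods of these arcs.

Form $\mathcal H_n$ by applying $n$ Dehn twists along each $\partial D_k$ to the $\beta$-curves. This inserts $n$ full twists between a strand of $J$ and a strand of $e$ in two places. Choose the directions so that the twists in $D_1$ raise the linking number and those in $D_2$ lower it. The result is an admissible diagram for a link $J_n\cup e$, and $J_n$ has the required isotopy and homology classes.

View $\mathcal H_n$ as obtained from $\mathcal H_1$ by $n-1$ twists in smaller disks $D_k'\subset D_k$. Consider a generator with no coordinate in $D_1'\cup D_2'$. If a choice of basepoint types has at most one point in $D_k'$, then twisting in $D_k'$ is an isotopy in the complement of those basepoints, and does not change the corresponding grading of the generator. So twisting in $D_1'$ changes only $\gr_{z,z'}$, and twisting in $D_2'$ changes only $\gr_{w,z'}$. By \eqref{eq:lk} each drops by $2(n-1)$. Hence $\bar\delta$ drops by $n-1$.

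Now take any generator. It has at most one coordinate in each $D_k$, since only one $\beta$-curve meets that disk. This coordinate can be moved out of $D_k'$ one turn of the spiral at a time. Each step is across an embedded bigon that contains exactly one basepoint and no other coordinate. Such a bigon has index one, and its basepoint counts in two of the four gradings, so $\bar\delta$ is unchanged. Thus every generator of $\mathcal H_n$ has $\bar\delta\le c-n$. The extra pair of basepoints only tensors $\widehat{HFL}$ with a fixed graded vector space.
\end{proof}

Let $W\colon Y\to Y'$ be a definite cobordism given by one $2$-handle attached along $e$. The annulus $J\times[0,1]$ determines a class $\zeta\in H^2(W)$ extending $[J]$. Counting triangles gives maps $F_\s$ from the knot Floer complex of $(Y,J)$ to that of $(Y',J)$. They change the absolute gradings by $(c_1(\s)^2+1)/4$ and $(c_1(\s-\zeta)^2+1)/4$, and they are isomorphisms on homology after inverting $UV$.

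We use the mapping cone formula \cite[Theorem 1.1]{OSinteger}, \cite[Theorem 6.1]{OSrational}, in the graded form that carries along a second knot \cite{Zsurgery}; see also \cite[Section 14]{MO}. We need it only over $\F_2$ and with $U=V=0$. It says that $\widehat{CFK}(Y',J)$ is quasi-isomorphic to
\begin{equation}\label{eq:cone}
\operatorname{Cone}\Big(v+h\colon\bigoplus_{\s\in\Spinc(W)}\mathcal A_\s\longrightarrow\bigoplus_{\s\in\Spinc(W)}\mathcal B_\s\Big).
\end{equation}
Here $\mathcal B_\s$ is $\widehat{CFK}(Y,J,\s|_Y)$ shifted by the degree of $F_\s$, and its inclusion in the cone is $F_\s$. The sum of the $\mathcal A_\s$ is the link Floer complex of $J\cup e$ over $\F_2[U_e,V_e]$, split by relative spin$^c$ structures. Before the shifts are applied, $v$ carries the gradings $(\gr_{w,w'},\gr_{z,w'})$ to $(\gr_w,\gr_z)$, and $h$ does the same for $(\gr_{w,z'},\gr_{z,z'})$. Since $W$ is definite, completions play no role.

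\begin{lemma}\label{lem:transfer}
Let $W\colon Y\to Y'$ be a definite cobordism built from $2$-handles. Let $J\subset Y$ be a knot, and let $\zeta\in H^2(W)$ extend $[J]$. For every $r$ there are a knot $J'\subset Y'$ with $[J']=\zeta|_{Y'}$ and local maps
\[F_\s\colon U^{\kappa(\s)}V^{\kappa(\s-\zeta)}\,C(Y,J,\s|_Y)\longrightarrow C(Y',J',\s|_{Y'}),\qquad\s\in\Spinc(W),\]
such that for each $\t'$ the sum of the $F_\s$ with $\s|_{Y'}=\t'$ has $r$-small cone.
\end{lemma}

\begin{proof}
Suppose first that there is one handle, attached along $e$. Passing $J$ through $e$ changes the class of the annulus by a generator of the kernel of $H^2(W)\to H^2(Y)$, so we may assume that this class is $\zeta$. Replace $J$ by the knot $J_n$ of Lemma \ref{lem:twist}. This changes neither $\zeta$ nor the homotopy type of $C(Y,J,\t)$. Let $J'$ be the image of $J_n$ in $Y'$. The triangle maps are local and have the stated degrees.

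Modulo $(2,U,V)$, the cone of $\bigoplus F_\s$ is $\bigoplus\mathcal A_\s$, by \eqref{eq:cone}. The absolute $\delta$-grading of an element of $\mathcal A_\s$ in that cone can be computed using either $v$ or $h$. Average the two expressions. Since each $F_\s$ raises gradings by at most $1/4$, the result is at most $\bar\delta+5/4$. Both $U_e$ and $V_e$ lower $\bar\delta$. So by Lemma \ref{lem:twist} the homology of the cone is supported in $\delta\le c+5/4-n$.

The maps $F_\s$ are defined over $\Z$, and their cone modulo $(U,V)$ is finitely generated in each degree. By the universal coefficient theorem the same bound holds over $\Q$. Now take $n$ large.

In general, apply this to one handle at a time. The intermediate manifolds are rational homology spheres, so spin$^c$ structures on the pieces that agree along them glue uniquely. The cone of the composite is an extension of sums of $r$-small complexes, shifted by monomials with non-negative exponents. It is therefore $r$-small.
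\end{proof}

\section{The selection}

Lemma \ref{lem:transfer} produces a copy of the old complex for every spin$^c$ structure on $W$, and we want to keep only one conjugate pair. We will separate that pair from the others by removing an embedded sphere from a blow-up of $W$.

For even $M>0$, let $A_M=S^3_M(T_{2,M+1})$, which is an L-space. Let $B_M\colon A_M\to S^3$ be the reversed trace of the surgery. Its second homology is generated by a class $\eta$ with $\eta^2=-M$. Write $\kappa_M(k)$ for the value of $\kappa$ on the spin$^c$ structure with $\langle c_1,\eta\rangle=2k$.

\begin{lemma}\label{lem:block}
For all $k$ we have $|k|/2\le\kappa_M(k)\le|k|+k^2/2M$.
\end{lemma}

\begin{proof}
For $|k|\le M/2$, the formula for the $d$-invariants of surgeries \cite[Proposition 1.6]{NW} gives
\[\kappa_M(k)=V_{M/2-|k|}(T_{2,M+1})=\lceil|k|/2\rceil.\]
By the definition of $\kappa$, the function $\kappa_M(k)-k^2/2M$ has period $M$. It therefore lies in $[0,|k|]$ for all $k$. This gives the upper bound, and the lower bound for $|k|\ge M$. For $M/2\le|k|\le M$, periodicity gives $\kappa_M(k)=|k|-M/2+\lceil(M-|k|)/2\rceil\ge|k|/2$.
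\end{proof}

Let $\Lambda_N$ be $N$-surgery on the unknot. Let $D_N$ be the disk bundle over $S^2$ of Euler number $-N$, with a ball removed. It is a definite cobordism $\Lambda_N\to S^3$, and also a definite cobordism $S^3\to-\Lambda_N$. For $|c|\le N$ and $c\equiv N\pmod 2$, the spin$^c$ structure on $D_N$ with $c_1=c$ is sharp in both readings. Call its restriction to $\Lambda_N$ $\t_c$. Every spin$^c$ structure on $\Lambda_N$ arises in this way.

\begin{lemma}\label{lem:spheres}
\textup{(1)} Let $W\colon Y\to S^3$ be a definite $2$-handle cobordism and let $\Sigma\in H_2(W)$. There is an even $n$ with the following property. For all $q\ge2$ and all even $M>0$ there is a definite $2$-handle cobordism $W_1\colon Y\#A_M\to\Lambda_N$ such that $W_1\cup D_N$ is a blow-up of $W\natural B_M$, in which $H_2(D_N)$ is generated by
\[\Theta=\Sigma+8\eta+q(E_1+\dots+E_n)+E_1'+\dots+E_{15}'.\]
Here the $E_a$ and $E_b'$ are some of the exceptional classes, and $N=-\Theta^2$.

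\textup{(2)} For odd $N\ge3$ there is a definite $2$-handle cobordism $W_2\colon A_{N-1}\#-\Lambda_N\to S^3$ such that $D_N\cup W_2$ is a blow-up of $B_{N-1}$, in which $H_2(D_N)$ is generated by $\eta+E$ for an exceptional class $E$.
\end{lemma}

\begin{proof}
Attaching a $(-1)$-framed handle along an unknot in the outgoing $S^3$ blows up the cobordism, and adds a right-handed full twist to the strands through the unknot. With linking number zero, this can change any positive crossing of a knot to a negative one. We call this a \emph{free} move.

A negative crossing can be made positive by one twist with linking number $q$, followed by free moves. To see this, coil one strand so that $q$ parallel strands, including the two at the crossing, pass through the unknot. The full twist on these strands is $\sigma_1^2$ times a positive pure braid, and free moves make that pure braid trivial.

(1) In $Y$, band together meridians of the attaching circles to form an unknot $f_1$, so that its spanning disk, its trace in $W$ and a Seifert surface in $S^3$ together represent $\Sigma$. In $A_M$, let $f_2$ be the $(8,1)$-cable of a meridian of the attaching circle of $B_M$. This is an unknot, and it represents $8\eta$ in the same way. Put $f=f_1\#f_2$.

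In the outgoing $S^3$, the knot $f_2$ is the $(8,8M+1)$-cable of $T_{2,M+1}$. Free moves on the companion turn it into $T_{8,8M+1}$, and further free moves unknot it. The image of $f_1$ can be unknotted by free moves and $n$ twists with linking number $q$. The number $n$ depends only on $f_1$, and we may take it to be even. Blow up $14$ meridians of $f$ as well. The $0$-framed unknot $f\subset Y\#A_M$ has now become an unknot in $S^3$ with framing $N-1$.

Attach all of these handles to the result of $+1$-surgery on $f$, which is again $Y\#A_M$. This gives $W_1$, ending at $\Lambda_N$. The cobordism $D_N$ is a handle along a meridian of $f$. If we attach that handle first, it is one more blow-up, and it supplies the class $E_{15}'$. In particular $W_1$ is definite.

(2) Let $f\subset A_{N-1}$ be a meridian of the attaching circle of $B_{N-1}$. A handle along $f$ with framing $-N$ gives $D_N$. Now attach the handle of $B_{N-1}$. Then $f$ becomes $T_{2,N}$ with framing $-1$. Free moves unknot it, so these handles form a cobordism $W_2$ ending at $S^3$. If the handle along $f$ is attached last, it is a blow-up with class $E$, and the sphere in $D_N$ represents $\eta+E$.
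\end{proof}

\begin{proposition}\label{prop:select}
Let $W\colon Y\to S^3$ be a definite cobordism built from $2$- and $3$-handles. Suppose that $C=C(Y,J,\t)$ is knot-like, that $C\sim\overline C$, and that $\t$ and $\t-[J]$ extend to sharp spin$^c$ structures $\s_w$ and $\s_z$ on $W$. Then $C$ is realized.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the $3$-handles.} Upside down, $W$ consists of $1$- and $2$-handles attached to $S^3$. For each $1$-handle choose a circle that runs once over it and misses the other handles. These circles survive to $Y$. Perform large positive surgeries on them in turn. At each stage use Lemma \ref{lem:large}, with a diagram whose marked points specify both $J$ and the circle.

We obtain a knot in a manifold $Y^+$ with the same complex $C$. Its two spin$^c$ structures extend sharply over the definite cobordism $Y^+\to Y$ to $\t$ and $\t-[J]$. The new handles cancel the $3$-handles of $W$. So we may assume that $W$ has only $2$-handles. In particular, $H^2(W)$ is torsion-free.

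\emph{Step 2: choosing a class.} Put $\zeta=\s_w-\s_z$ and $\omega(\s)=\kappa(\s)+\kappa(\s-\zeta)$. Take $r$ from Lemma \ref{lem:lift} for $C$. Choose $\rho\ge0$ so that $U^aV^bC(Y,J,\t')$ is $r$-small for all $\t'$ whenever $a+b>\rho$.

Blow up $W$ at two sets of points, each of size greater than $\rho$. Extend $\s_w$ so that $c_1$ is $1$ on all the new classes. Extend $\s_z$ so that $c_1$ is $1$ on the first set and $-1$ on the second. Both remain sharp, and we keep the notation $W$, $\zeta$ and $\omega$.

Suppose that $\omega(\s)\le\rho$ and $c_1(\s)=a\,c_1(\s_w)+b\,c_1(\s_z)$ with $a,b\in\Q$. The values of $c_1(\s)$ on the two sets are $a+b$ and $a-b$, and the value of $c_1(\s-\zeta)$ on the second set is $a-b-2$. All three must be $\pm1$. So $(a,b)$ is $(1,0)$ or $(0,-1)$, that is, $\s$ is $\s_w$ or $\overline{\s_z}$.

Call $\s$ \emph{bad} if $\omega(\s)\le\rho$ and $\s\ne\s_w,\overline{\s_z}$. There are finitely many bad $\s$, and none has $c_1(\s)$ in the span of $c_1(\s_w)$ and $c_1(\s_z)$. Put $g=100(\rho+1)$. We can therefore choose first $\Sigma\in H_2(W)$, and then $q$, so that
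\begin{equation}\label{eq:gap}
\langle c_1(\s_w),\Sigma\rangle=\langle c_1(\s_z),\Sigma\rangle=0,\qquad
g\le|\langle c_1(\s),\Sigma\rangle|\le q-g\quad\text{for bad }\s.
\end{equation}
Apply Lemma \ref{lem:spheres}(1), with $M$ so large that
\[N=-\Sigma^2+64M+nq^2+15\le96M.\]
This is possible because $n$ and $q$ do not depend on $M$. By \eqref{eq:gap}, $\Sigma^2$ is even, so $N$ is odd.

\emph{Step 3: passing to the lens space.} Extend $\zeta$ by zero over $W_1\cup D_N$. It vanishes on $\Theta$, and hence on $D_N$. Lemma \ref{lem:transfer}, applied to $W_1$, gives a null-homologous knot $J'\subset\Lambda_N$. Put $C_c=C(\Lambda_N,J',\t_c)$, which is knot-like. For $|c|\le N$, spin$^c$ structures on $W_1$ that restrict to $\t_c$ correspond to those on $W_1\cup D_N$ with $\langle c_1,\Theta\rangle=c$, and this correspondence preserves $\kappa(\s)$ and $\kappa(\s-\zeta)$. We claim the following.
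\begin{enumerate}
\item[(a)] $C_1\le C$.
\item[(b)] For each odd $c$ with $|c|\le N$, there is a local map $(UV)^eC\to C_c$ for some integer $e\le(|c|-1)/4$.
\end{enumerate}

For (a), consider $\s$ with $\langle c_1(\s),\Theta\rangle=1$. Since $A_M$ is an L-space, the domain of $F_\s$ is $r$-small if $\omega(\s)>\rho$. Suppose that $\omega(\s)\le\rho$. Then $\omega(\s|_W)\le\rho$ as well. Lemma \ref{lem:block} gives $|\langle c_1(\s),\eta\rangle|\le4\rho$, and the value of $c_1(\s)$ on each $E_b'$ is at most $4\rho+1$ in absolute value. It follows that $\langle c_1(\s),\Sigma\rangle$ is within $92\rho+16<g$ of a multiple of $q$. By \eqref{eq:gap}, $\s|_W$ is not bad, so it is $\s_w$ or $\overline{\s_z}$. By \eqref{eq:conj}, the domain of $F_\s$ is then $U^aV^bC$ or $U^aV^b\overline C$ with $a,b\ge0$. Both admit local maps to $C$, because $\overline C\sim C$. Lemma \ref{lem:lift} gives (a).

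For (b), write $c=16k+x$, where $x$ has the same sign as $c$ and $|x|\le15$. Choose $\s$ to be $\s_w$ on $W$, to have $\langle c_1,\eta\rangle=2k$, and to have $c_1=\pm1$ on the exceptional classes added in Lemma \ref{lem:spheres}. Choose these signs to sum to zero on the $E_a$ and to $x$ on the $E_b'$. Then $\langle c_1(\s),\Theta\rangle=c$ and $\kappa(\s)=\kappa(\s-\zeta)=\kappa_M(k)$. Since $|k|\le N/16\le6M$, Lemma \ref{lem:block} gives
\[\kappa_M(k)\le4|k|\le(|c|-1)/4.\]
So $F_\s$ is the required map.

\emph{Step 4: passing to $S^3$.} Apply Lemma \ref{lem:transfer} to $W_2$ and the mirror of $J'$, with $\zeta=0$ and with $r$ taken from Lemma \ref{lem:lift} for $C^*$. We get a knot $K\subset S^3$, with complex $D$, and local maps
\[F_\s\colon(UV)^{\kappa(\s)}C_c^*\longrightarrow D\]
whose sum has $r$-small cone. Here $\s$ restricts to $\t_c$, with $|c|\le N$.

Extend $\s$ sharply over $D_N$. Then $c=2k+x$, where $2k$ and $x$ are the values of $c_1$ on $\eta$ and $E$. By Lemma \ref{lem:block},
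\[\kappa(\s)\ge\frac{|k|}2+\frac{|x|-1}4\ge\frac{|c|-1}4.\]
So the dual of the map in (b) gives a local map from the domain of each $F_\s$ to $C^*$. Lemma \ref{lem:lift} yields $D\le C^*$.

Conversely, taking $k=0$ and $x=1$ gives a sharp $\s$ with $c=1$. Hence $C_1^*\le D$, and $C^*\le C_1^*$ by (a). Thus $D\sim C^*$, and the mirror of $K$ realizes $C$.
\end{proof}

\section{The knots}

For any rational homology sphere $Y_0$, remove a ball from $Y_0$, take the product with an interval, and remove a ball from the result. This gives a cobordism
\[Q\colon Y_0\#-Y_0\longrightarrow S^3\]
with $b_1=b_2=0$, built from $2$- and $3$-handles. For each $\t_0$, the spin$^c$ structure $\t_0\#\t_0$ extends over $Q$. The extension is sharp, since both $d$-invariants vanish.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition is necessary by \eqref{eq:conj}. Suppose that $C\sim\overline C$. By Lemma \ref{lem:cellular}, $C$ is cellular. The complexes $S$ and $C'$ of Lemma \ref{lem:positive} are then both locally equivalent to their conjugates. Since the realized classes form a group, it is enough to realize these two. So we may assume that $C$ is positive.

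By Lemmas \ref{lem:cube} and \ref{lem:diagram}, we have $C\simeq C(Y,J,\t)$, together with $X\colon Y\to Y_0$ and $\t_0$. Since $\t_0$ is simple, also $C\simeq C(Y\#-Y_0,J,\t\#\t_0)$. Consider the definite cobordism
\[Y\#-Y_0\xrightarrow{\ X\ }Y_0\#-Y_0\xrightarrow{\ Q\ }S^3.\]
Both $\t\#\t_0$ and $(\t-[J])\#\t_0$ extend sharply over it. Proposition \ref{prop:select} now shows that $C$ is realized.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QHS}]
The complex is knot-like and agrees with $C(Y\#-Y,J,\t\#\t)$. As $[J]=0$, Proposition \ref{prop:select} applies to $Q$ with $Y_0=Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eps}]
For $n\ge2$, consider the following complex $G_n$, which is modeled on the example in \cite[Proposition 9.4]{OSS}.
\[\begin{array}{c|ccccc}
 & a & x & b & b' & c\\ \hline
\text{degree} & 1 & 0 & 0 & 0 & -1\\
\text{position} & (1,1) & (0,0) & (1-n,1) & (1,1-n) & (1-n,1-n)
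\end{array}\]
The differential is $\partial a=b-b'-x$ and $\partial b=\partial b'=c$. This complex is knot-like and isomorphic to its conjugate, and it is cellular by Lemma \ref{lem:cellular}. By Theorem \ref{thm:main} it is locally equivalent to the complex of a knot $K_n$.

The arrow from $a$ to $x$ has weight $UV$. So $x$ splits off modulo $UV$, and $\varep(K_n)=0$. The homology is generated by either $x$ or $b-b'$, which gives
\[\Upsilon_{K_n}(t)=\max\big(0,\ n\min(t,2-t)-2\big).\]
This is non-zero for $n=3$ and identically zero for $n=2$.

Finally, $x$ defines a local map $R\to G_2$. A local map $G_2\to R$ would vanish on $a$, $b$ and $b'$ for grading reasons, hence on $UVx$, which is absurd. Since $G_2\le G_2^{\otimes k}$ for all $k\ge1$, no positive power of $G_2$ is locally trivial.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not cover classes with no finite representative, nor finite complexes over $\F_2$ that are not cellular, and we do not know which of those are realized. These hypotheses are used only to produce the Heegaard diagram of Lemma \ref{lem:diagram}. By Theorem \ref{thm:QHS}, to realize any further self-conjugate class in $S^3$ it is enough to realize it by a null-homologous knot in a simple spin$^c$ structure on some rational homology sphere.
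\end{remark}

\end{document}
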